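\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\E}{\mathbb E}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent
{\bf Random three term recurrences and the Lee--Yang property of counting statistics for all $\beta>0$}

\vspace{5mm}
\small
\begin{quote}
Consider the probabilities that an interval contains exactly $k$ eigenvalues of a $\beta$ ensemble. For $\beta=2$ their generating function is a Fredholm determinant with all its zeros on the negative real axis, and this underlies the local limit theorem of Forrester and Lebowitz. We prove that the zeros lie on this axis for every $\beta>0$. The result covers arcs in the circular ensemble, half lines in the Gaussian, Laguerre and Jacobi ensembles, and the bulk, soft edge and hard edge limits. In particular the number of points of the Sine$_\beta$ process in an interval is a sum of independent Bernoulli variables, and it obeys a local limit theorem with an explicit rate. The proof evaluates the random three term recurrences for these ensembles at a fixed argument. The number of zeros becomes the winding number of a Markov chain, and each step of the chain is shown to be totally positive. The same property shows that the circular and bulk counts decrease in convex order as $\beta$ increases, so that the number variance and the gap probability are monotone in $\beta$. For an arbitrary weight we prove that the probabilities are log-concave in $k$.
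\end{quote}

\section{Introduction}
A $\beta$ ensemble on the line is specified by the probability density function (PDF)
\begin{equation}\label{1.1}
{1\over C}\prod_{l=1}^n g(x_l)\prod_{1\le j<k\le n}|x_k-x_j|^\beta ,\qquad \beta>0,
\end{equation}
where here and below $C$ stands for a normalization. The Gaussian, Laguerre and Jacobi ensembles have the weights
\begin{equation}\label{1.2}
e^{-x^2/2},\qquad x^ae^{-x}\ \ (x>0),\qquad x^a(1-x)^b\ \ (0<x<1)
\end{equation}
respectively, with $a,b>-1$. The circular ensemble has the PDF
\begin{equation}\label{1.3}
{1\over C}\prod_{1\le j<k\le n}|e^{i\theta_k}-e^{i\theta_j}|^\beta ,\qquad 0\le\theta_j<2\pi .
\end{equation}
Let $N(J)$ be the number of points in a set $J$, and put
\begin{equation}\label{1.4}
E_\beta(k;J)={\rm Pr}(N(J)=k),\qquad \Xi_\beta(z;J)=\sum_{k\ge0}E_\beta(k;J)z^k .
\end{equation}
For $\beta=2$ the points form a determinantal process with Hermitian kernel, and so
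\begin{equation}\label{1.5}
\Xi_\beta(z;J)=\prod_j(1-p_j+p_jz),\qquad 0\le p_j\le1,
\end{equation}
where the $p_j$ are the eigenvalues of the kernel restricted to $J$ (see e.g.~\cite{HKPV}). A factorization (\ref{1.5}) says that $N(J)$ is distributed as a sum of independent Bernoulli variables. Equivalently, in the finite case, every zero of $\Xi_\beta$ lies in $(-\infty,0]$. We refer to this location of the zeros as the Lee--Yang property.

Forrester and Lebowitz \cite{FL14} used (\ref{1.5}) to prove a local limit theorem, that is, a Gaussian approximation to the individual probabilities $E_2(k;J)$. Identities between gap probabilities allowed them to treat the bulk at $\beta=4$ as well. For $\beta=1$ one can deduce (\ref{1.5}), by discretization, from Purbhoo's theorem that totally nonnegative Pl\"ucker coordinates define a stable polynomial \cite{Pu18}. All of these arguments depend on a determinant. They leave open whether the Lee--Yang property and the local limit theorem hold at non-classical values of $\beta$.

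Let us recall what is available for general $\beta$. The bulk central limit theorem of Costin and Lebowitz \cite{CL95} was extended to all $\beta$ by Killip \cite{Ki08} and by Kritchevski, Valk\'o and Vir\'ag \cite{KVV12}, and to general potentials by Bourgade, Mody and Pain \cite{BMP22}. A Berry--Esseen bound was given by Feng, Tian and Wei \cite{FTW}. Its error is of the same order as the largest of the $E_\beta(k;J)$, so it does not determine these probabilities. Log-concavity in the position of an individual eigenvalue is proved in \cite{BK24}, and orderings in $\beta$ of the largest eigenvalue in \cite{Ba24}. Recent work on the bulk state \cite{QV25,AN26,DM26} concerns its correlation functions.

The purpose of this paper is to establish the Lee--Yang property and the local limit theorem for all $\beta>0$. We take our starting point from Forrester and Rains \cite{FR05}. They read Anderson's integral \cite{An91} as the law of the zeros of a random rational function, and deduced that the characteristic polynomial of a classical $\beta$ ensemble obeys a three term recurrence with independent coefficients. In \cite{FR05} this serves as a sampling method. Here we fix the argument of the polynomial. The successive rational functions then take values which form a Markov chain on the projective line, and the number of zeros on one side of the argument is the winding number of the chain. The parameter $\beta$ enters only through the shapes of gamma variables. Multiplication by a gamma variable is a totally positive operation whatever its shape, and this is what replaces the determinant.

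In Section 2 we show that the winding number of a totally positive chain has the Lee--Yang property. In Section 3 this is applied to half lines in the Gaussian ensemble, then to the Jacobi and Laguerre ensembles, and then to arcs in the circular ensemble. For the Jacobi and circular cases we use the recurrences of Killip and Nenciu \cite{KN04}. The bulk and edge limits are taken in Section 4, where the local limit theorem is deduced. In Section 5 total positivity is used a second time, to compare different values of $\beta$.

The restriction to intervals is necessary, since for a union of two arcs the Lee--Yang property can fail when $\beta>2$ (Section 3.3). We have not been able to decide whether it holds for an interval and a general weight in (\ref{1.1}), or for a bounded interval in the finite Gaussian ensemble. In that generality the Appendix proves the weaker statement that $E_\beta(k;J)$ is log-concave in $k$. This is enough to turn a central limit theorem into a local one.

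\section{Totally positive chains and winding numbers}
\setcounter{equation}{0}
Let $K(x,dy)$ be a Markov kernel on an interval. We call $K$ totally positive if
\begin{equation}\label{2.1}
\det[K(x_i,A_j)]_{i,j=1,\dots,m}\ge0
\end{equation}
for every $m$, all points $x_1<\dots<x_m$ and all disjoint intervals $A_1<\dots<A_m$. Equivalently, the signed measure $\det[K(x_i,dy_j)]$ is nonnegative on $W_m=\{y_1<\dots<y_m\}$. For integrable functions $f_1,\dots,f_m$, expansion of the determinants gives the composition formula
\begin{equation}\label{2.2}
\det\Big[\int K(x_i,dy)f_j(y)\Big]=\int_{W_m}\det[K(x_i,dy_j)]\,\det[f_j(y_i)] .
\end{equation}
Points with two equal coordinates do not contribute, as the last determinant vanishes there. The following facts are standard \cite{Ka68}.

\begin{lemma}\label{l1}
The following kernels are totally positive.
\begin{itemize}
\item[(i)] A product of totally positive kernels.
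\item[(ii)] The deterministic kernel given by a nondecreasing map.
\item[(iii)] A kernel which leaves invariant each cell of a countable partition of $\rr$ into points and intervals, and which is totally positive on each cell.
\item[(iv)] A kernel with density
$$
f(x)h(y)e^{u(x)v(y)}\qquad{\rm or}\qquad f(x)h(y)\int_\rr e^{\lambda u(x)}e^{\lambda v(y)}\rho(\lambda)\,d\lambda ,
$$
where $f,h,\rho\ge0$ and $u,v$ are increasing.
\end{itemize}
\end{lemma}

\noindent
Proof. \quad For (i) take $f_j=L(\cdot,A_j)$ in (\ref{2.2}), where $L$ is the second kernel. In (ii) the signed measure is zero if two of the $x_i$ have the same image, and otherwise its restriction to $W_m$ is a unit point mass. In (iii) the determinant vanishes unless each cell contains as many of the $x_i$ as of the $y_j$. In that case it is block diagonal, with one block for each cell. Part (iv) follows from the classical inequality $\det[e^{u_iv_j}]\ge0$ for increasing $u_i$ and $v_j$, combined in the second case with the composition formula in the variable $\lambda$. \hfill$\square$

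\medskip
We say that a kernel on $\rr$ is admissible if it is totally positive and $K(x+1,A+1)=K(x,A)$ for all $x$ and $A$. Products of admissible kernels are admissible. Their relevance comes from a theorem of Aissen, Schoenberg and Whitney \cite{ASW52}: a nonzero polynomial $\sum a_kz^k$ with $a_k\ge0$ has all its zeros in $(-\infty,0]$ if and only if every minor of the Toeplitz matrix $[a_{j-i}]$ is nonnegative.

\begin{prop}\label{p1}
Let $\omega$ be obtained from a fixed starting point by finitely many independent steps with admissible kernels. Suppose that $\lfloor\omega\rfloor$ is almost surely nonnegative and bounded. Then every zero of $\E z^{\lfloor\omega\rfloor}$ lies in $(-\infty,0]$.
\end{prop}

\noindent
Proof. \quad Let $K$ be the product of the kernels, $\omega_0$ the starting point, and $a_k={\rm Pr}(\lfloor\omega\rfloor=k)$. By periodicity
$$
a_{j-i}=K(\omega_0+i,[j,j+1)).
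$$
Every minor of $[a_{j-i}]$ is therefore of the form (\ref{2.1}). \hfill$\square$

\medskip
This is a continuous counterpart of the use of lattice paths on a cylinder to produce totally nonnegative Toeplitz matrices \cite{LP12}.

To apply it, we regard $\rr$ as the universal cover of the projective line by setting
\begin{equation}\label{2.3}
\sigma=-\cot\pi\omega .
\end{equation}
On each interval $(k,k+1)$ the coordinate $\sigma$ increases from $-\infty$ to $\infty$. An affine map of $\sigma$ with positive slope is lifted to $\omega$ by requiring that it fix the integers and preserve $\lfloor\omega\rfloor$. The inversion $\sigma\mapsto-1/\sigma$ is lifted as
\begin{equation}\label{2.4}
H:\ \omega\mapsto\omega+{\textstyle{1\over2}} .
\end{equation}
Thus $H$ raises $\lfloor\omega\rfloor$ by one when $\sigma>0$, and leaves it unchanged when $\sigma<0$.

\begin{lemma}\label{l2}
The following steps are admissible: the inversion $H$; the map $\sigma\mapsto\sigma+\xi$, with $\xi$ a constant or a Gaussian variable; and the maps $\sigma\mapsto G\sigma$ and $\sigma\mapsto\sigma/G$, with $G$ a gamma variable of any shape $c>0$.
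\end{lemma}

\noindent
Proof. \quad Periodicity is clear, and the deterministic steps are covered by Lemma \ref{l1}(ii). The Gaussian step preserves the integers and the open intervals between them. If $\xi$ has variance $v$, its density on each interval has the form $f(\sigma)h(\sigma')e^{\sigma\sigma'/v}$. The two gamma steps preserve the points of ${1\over2}\zz$ and the open intervals between them, on each of which $\sigma$ has a fixed sign. Taking $G$ to have unit scale, their densities are proportional to
$$
|\sigma|^{-c}|\sigma'|^{c-1}e^{-\sigma'/\sigma}\qquad{\rm and}\qquad|\sigma|^{c}|\sigma'|^{-c-1}e^{-\sigma/\sigma'} .
$$
Since $-1/\sigma$ is increasing on each half line, parts (iii) and (iv) of Lemma \ref{l1} apply in all three cases. \hfill$\square$

\section{Zeros of the generating function in the finite ensembles}
\setcounter{equation}{0}
\subsection{The Gaussian ensemble}
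Let $r_1,\dots,r_n$ be standard Gaussians and let $s_j$ $(j=1,\dots,n-1)$ be gamma variables of shape $j\beta/2$ and unit scale, all independent. Put $C_{-1}=0$, $C_0=1$ and
\begin{equation}\label{3.1}
C_j(x)=(x-r_j)C_{j-1}(x)-s_{j-1}C_{j-2}(x).
\end{equation}
The zeros of $C_n$ have the PDF (\ref{1.1}) with the Gaussian weight. This is shown in \cite[Section 6.2]{FR05} by iterating Anderson's result, and is equivalent to the tridiagonal model of Dumitriu and Edelman \cite{DE02}. In the first derivation $C_j/C_{j-1}$ is the random rational function
$$
x-r_j-\sum_{i=1}^{j-1}{w_i\over x-y_i},
$$
whose poles $y_i$ are the zeros of $C_{j-1}$ and whose coefficients $w_i$ are independent gamma variables of shape $\beta/2$.

Now fix $x$, and let $\sigma_j=C_j(x)/C_{j-1}(x)$ be the value of this function. Then
\begin{equation}\label{3.2}
\sigma_1=x-r_1,\qquad \sigma_j=x-r_j+s_{j-1}\Big(-{1\over\sigma_{j-1}}\Big),
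\end{equation}
and almost surely no $\sigma_j$ vanishes.

\begin{thm}\label{t1}In the Gaussian ensemble, for every $\beta>0$, every $n$ and every half line $J$, the factorization (\ref{1.5}) holds.
\end{thm}

\noindent
Proof. \quad We have $C_n(x)=\det(x-T)$, where $T$ is the symmetric tridiagonal matrix with diagonal entries $r_j$ and off-diagonal entries $\sqrt{s_j}$. The $\sigma_j$ are the pivots of $x-T$. By Sylvester's law of inertia,
\begin{equation}\label{3.3}
N((-\infty,x))=\#\{j:\ \sigma_j>0\}.
\end{equation}
Start from $\omega={1\over2}$, so that $\sigma=0$, and add $x-r_1$. For $j=2,\dots,n$ apply $H$, multiply by $s_{j-1}$, and add $x-r_j$. Finish with one more application of $H$. By (\ref{3.2}) the $j$th application of $H$ is made at $\sigma=\sigma_j$, and the other steps do not change $\lfloor\omega\rfloor$. The final value of $\lfloor\omega\rfloor$ is therefore (\ref{3.3}). Lemma \ref{l2} and Proposition \ref{p1} give the result for $J=(-\infty,x)$. For the complementary half line, replace $\Xi_\beta(z;J)$ by $z^n\Xi_\beta(1/z;J)$. \hfill$\square$

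\medskip
No relation between the parameters of the $r_j$ and $s_j$ has been used. The conclusion thus holds for any symmetric tridiagonal matrix with independent entries, Gaussian on the diagonal and square roots of gamma variables off it. This includes the parameter dependent Gaussian model at the end of \cite[Section 6.2]{FR05}.

\subsection{The Jacobi ensemble and its Laguerre limit}
The Jacobi and Laguerre recurrences of \cite{FR05} involve convex combinations and additive gamma variables, which are not among the steps of Lemma \ref{l2}. We use instead a recurrence which can be written with multiplicative noise only.

Let $\pi_1,\dots,\pi_{2n-1}$ be independent beta variables, with
\begin{align*}
\pi_{2j-1}&\sim B\big[(n-j)\beta/2+a+1,\ (n-j)\beta/2+b+1\big],\\
\pi_{2j}&\sim B\big[(n-j)\beta/2,\ (n-j-1)\beta/2+a+b+2\big].
\end{align*}
Put $\pi_0=0$ and $\zeta_j=(1-\pi_{j-1})\pi_j$, and define
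\begin{equation}\label{3.4}
Q_0=1,\qquad Q_1=t,\qquad Q_{j+1}(t)=tQ_j(t)-\zeta_jQ_{j-1}(t).
\end{equation}
Then the zeros of $Q_{2n}$ are $\pm\sqrt{x_1},\dots,\pm\sqrt{x_n}$, where $(x_1,\dots,x_n)$ has the PDF (\ref{1.1}) with the Jacobi weight. This is \cite[Theorem 2]{KN04}, after mapping $[-2,2]$ to $[0,1]$ and writing the coefficients of that paper as $\alpha_{j-1}=2\pi_j-1$. The tridiagonal matrix given there is the one whose characteristic polynomials are the $Q_{2j}(\sqrt x)$.

\begin{thm}\label{t2}
In the Jacobi and Laguerre ensembles, for every $\beta>0$, every $n$, all $a,b>-1$ and every half line $J$, the factorization (\ref{1.5}) holds.
\end{thm}

\noindent
Proof. \quad Consider first the Jacobi ensemble. Fix $0<x<1$, and put $t=\sqrt x$ and
$$
\sigma_j={1\over1-\pi_{j-1}}\,{Q_j(t)\over Q_{j-1}(t)}\qquad(j=1,\dots,2n).
$$
By (\ref{3.4}) we have $(1-\pi_j)\sigma_{j+1}=t-\pi_j/\sigma_j$, and so
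\begin{equation}\label{3.5}
\sigma_1=t,\qquad \sigma_{j+1}=t+{\pi_j\over1-\pi_j}\Big(t-{1\over\sigma_j}\Big).
\end{equation}
Almost surely no $\sigma_j$ vanishes. The $\sigma_j$ are positive multiples of the pivots of $t-T$, where now $T$ is the $2n\times2n$ tridiagonal matrix with zero diagonal and off-diagonal entries $\sqrt{\zeta_j}$. Hence the number of positive $\sigma_j$ is $n+N((0,x))$.

The ratio $\pi_j/(1-\pi_j)$ is distributed as $G_j/G_j'$, with $G_j$ and $G_j'$ independent gamma variables. Thus (\ref{3.5}) consists of five steps from Lemma \ref{l2}: apply $H$, add $t$, multiply by $G_j$, divide by $G_j'$, and add $t$. Start at the point of $(0,1)$ with $\sigma=t$, carry out these steps for $j=1,\dots,2n-1$, and finish with $H$. Then $\lfloor\omega\rfloor=n+N((0,x))$, and Proposition \ref{p1} applies. The complementary half line is treated as before.

For the Laguerre ensemble, multiply the Jacobi points by $b$ and let $b\to\infty$. By dominated convergence the coefficients of $\Xi_\beta$ converge, and by Hurwitz's theorem the zeros remain in $(-\infty,0]$. \hfill$\square$

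\subsection{The circular ensemble}
For $\nu>0$ let $\gamma$ be a random point of the unit disc with density $(\nu/\pi)(1-|\gamma|^2)^{\nu-1}$. Let $M_\nu$ be the kernel of the step
\begin{equation}\label{3.6}
\omega\mapsto\omega+h_\omega(\gamma),\qquad
h_\omega(\gamma)={1\over\pi}\,{\rm Im}\,\log{1-\gamma\over1-\gamma e^{2\pi i\omega}} .
\end{equation}
We require the description of (\ref{1.3}) by relative Pr\"ufer phases, due to Killip and Stoiciu \cite[Section 2]{KS09} and based on \cite{KN04}. Fix an arc $J$ of length $2\pi\ell$, where $0<\ell<1$. Let $\omega_0=\ell$. For $k=0,\dots,n-2$ obtain $\omega_{k+1}$ from $\omega_k$ by an independent step $M_{\nu_k}$ followed by the addition of $\ell$, where
\begin{equation}\label{3.7}
\nu_k=(n-k-1)\beta/2 .
\end{equation}
Then, with $U$ uniform on $[0,1)$ and independent of the chain,
\begin{equation}\label{3.8}
N(J)\ \mathop{=}^{\rm d}\ \lfloor\omega_{n-1}+U\rfloor .
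\end{equation}
The step (\ref{3.6}) is not one of those in Lemma \ref{l2}. However, up to factors depending on a single variable, its density is a function of $\omega+\omega'$, and this function is a Laplace transform.

\begin{lemma}\label{l3}
For every $\nu>0$ the kernel $M_\nu$ is admissible.
\end{lemma}

\noindent
Proof. \quad On the circle $\zeta=e^{2\pi i\omega}$ the step is
$$
\zeta\mapsto{1-\gamma\over1-\bar\gamma}\,{\zeta-\bar\gamma\over1-\gamma\zeta},
$$
which is the automorphism of the disc fixing $1$ and sending $\bar\gamma$ to $0$. Its lift (\ref{3.6}) fixes the integers, preserves the intervals between them and is periodic. By Lemma \ref{l1}(iii) it suffices to consider $0<\omega<1$.

The coordinate (\ref{2.3}) is $\sigma=i(1+\zeta)/(1-\zeta)$. In this coordinate the step reads $\sigma'=(\sigma-X)/Y$, where $X+iY=i(1+\bar\gamma)/(1-\bar\gamma)$. The pair $(X,Y)$ has density proportional to
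$$
Y^{\nu-1}\big(X^2+(1+Y)^2\big)^{-\nu-1},\qquad Y>0 .
$$
Substituting $X=\sigma-Y\sigma'$, we find that the density of $\sigma'$ is a constant times
$$
\int_0^\infty{Y^\nu\,dY\over\big(1+\sigma^2+2Y(1-\sigma\sigma')+Y^2(1+\sigma'^2)\big)^{\nu+1}} .
$$
Write $\phi=\pi\omega$, $\phi'=\pi\omega'$ and $Y=e^s\sin\phi'/\sin\phi$. The integral becomes
\begin{equation}\label{3.9}
(\sin\phi\sin\phi')^{\nu+1}\int_{-\infty}^\infty\big(2\cosh s-2\cos u\big)^{-\nu-1}ds,\qquad u=\phi+\phi'\in(0,2\pi).
\end{equation}
Now $2\cosh s-2\cos u=|2\sin((u+is)/2)|^2$. Also, the normalization integral of the Meixner--Pollaczek weight states that for $0<{\rm Re}\,w<2\pi$
$$
\Big(2\sin{w\over2}\Big)^{-\nu-1}=\int_{-\infty}^\infty e^{(w-\pi)\lambda}m(\lambda)\,d\lambda,\qquad
m(\lambda)={|\Gamma((\nu+1)/2+i\lambda)|^2\over2\pi\Gamma(\nu+1)} .
$$
Taking $w=u+is$ and applying Plancherel's theorem in $s$ shows that the integral in (\ref{3.9}) equals
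$$
2\pi\int_{-\infty}^\infty e^{2\lambda\phi}e^{2\lambda\phi'}e^{-2\pi\lambda}m(\lambda)^2\,d\lambda .
$$
The density therefore has the second form in Lemma \ref{l1}(iv). \hfill$\square$

\begin{thm}\label{t3}
In the circular ensemble, for every $\beta>0$, every $n$ and every arc $J$, the factorization (\ref{1.5}) holds.
\end{thm}

\noindent
Proof. \quad In view of (\ref{3.8}), Lemma \ref{l3} and Proposition \ref{p1}, it remains to check that the step $\omega\mapsto\lfloor\omega+U\rfloor$ is admissible. We factor it in two.

First fix the integers, and send $\omega\in(k,k+1)$ to $k+{3\over4}$ with probability $\omega-k$ and to $k+{1\over4}$ otherwise. On each interval this kernel has rank two. Its only nontrivial minor of order two, at points $\omega<\omega'$, equals $\omega'-\omega>0$. It is thus admissible by Lemma \ref{l1}(iii). Then apply the nondecreasing map $y\mapsto\lfloor y+{1\over2}\rfloor$. \hfill$\square$

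\medskip
For $\beta>2$ the arc cannot be replaced by a union of two arcs. Take $n=2$, and let $J$ consist of two antipodal arcs, each of length $2\pi\epsilon$. As $\epsilon\to0$,
$$
E_\beta(0;J)\to1,\qquad E_\beta(1;J)\sim4\epsilon,\qquad E_\beta(2;J)\sim2\kappa\epsilon^2,\qquad
{1\over\kappa}={1\over\pi}\int_0^\pi\sin^\beta\phi\,d\phi .
$$
The discriminant of $\Xi_\beta$ is $(16-8\kappa+o(1))\epsilon^2$, and $\kappa>2$ precisely when $\beta>2$.

\section{Scaled limits and the local limit theorem}
\setcounter{equation}{0}
\subsection{Bulk and edge limits}
Let $\mathcal B$ be the class of random variables $X$ on the nonnegative integers such that
\begin{equation}\label{4.1}
\E z^X=e^{c(z-1)}\prod_{j\ge1}(1-p_j+p_jz),\qquad c\ge0,\quad0\le p_j\le1,\quad\sum_jp_j<\infty .
\end{equation}
Such an $X$ is a sum of independent Bernoulli variables and a Poisson variable. Its generating function is entire, with all zeros in $(-\infty,0]$. The Laguerre--P\'olya theorem (see \cite[Ch.~7]{Ka68}) identifies the functions (\ref{4.1}) with the locally uniform limits of polynomials of the form (\ref{1.5}).

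\begin{lemma}\label{l4}
If $X_n\in\mathcal B$ converge in distribution to a finite random variable $X$, then $X\in\mathcal B$ and all moments converge.
\end{lemma}

\noindent
Proof. \quad Put $\mu_n=\E X_n$. From (\ref{4.1}) we have ${\rm Var}\,X_n\le\mu_n$, so tightness and Chebyshev's inequality show that $\mu_n$ is bounded. Also $|\E z^{X_n}|\le e^{\mu_n|z-1|}$. The generating functions converge on the unit disc, and hence locally uniformly on $\mathbb C$ by Vitali's theorem. Both assertions follow. \hfill$\square$

\medskip
We use three known limits.
\begin{itemize}
\item The points $n\theta_j/2\pi$ of the circular ensemble converge to a stationary process of unit density \cite{KS09}. This is the Sine$_\beta$ process of Valk\'o and Vir\'ag \cite{VV09}, rescaled to unit density \cite{Na14}.
\item For each $k$, the $k$ largest points of the Gaussian ensemble converge jointly, after soft edge scaling, to the $k$ largest points of the Airy$_\beta$ process \cite{RRV11}.
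\item For each $k$, the $k$ smallest points of the Laguerre ensemble converge jointly, after hard edge scaling, to those of the hard edge process \cite{RR09}.
\end{itemize}
The last two processes have finitely many points in $(s,\infty)$ and $(0,s)$ respectively.

\begin{thm}\label{t4}
For every $\beta>0$ the following counts belong to $\mathcal B$: the number of points of Sine$_\beta$ in a bounded interval, of Airy$_\beta$ in $(s,\infty)$, and of the hard edge process in $(0,s)$. In the first case $c=0$, so that the count is a sum of independent Bernoulli variables.
\end{thm}

\noindent
Proof. \quad The counts of Theorems \ref{t1}--\ref{t3} converge in distribution to those in the statement whenever the endpoints almost surely carry no point of the limit process. Lemma \ref{l4} then applies. By stationarity this covers every interval in the bulk. At the edges it covers all but countably many $s$. The remaining values follow by approximating the open interval from within and using Lemma \ref{l4} again.

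If $c>0$ in (\ref{4.1}), then ${\rm Pr}(X\ge k)\ge e^{-c}c^k/k!$. For Sine$_\beta$ and a fixed interval, Holcomb and Valk\'o \cite{HV17} proved that
$$
\log{\rm Pr}(X\ge k)\sim-{\beta\over2}k^2\log k\qquad(k\to\infty).
$$
Hence $c=0$. \hfill$\square$

\subsection{The local limit theorem}
The consequences of (\ref{4.1}) for the individual probabilities are classical; see the survey \cite{Pi97}. We include the short proof of the one that we need most.

\begin{cor}\label{c1}
Let $N(J)$ be any of the counts in Theorems \ref{t1}--\ref{t4}, with mean $\mu$ and variance $v>0$. There is an absolute constant $A$ such that
\begin{equation}\label{4.2}
\sup_k\Big|E_\beta(k;J)-{1\over\sqrt{2\pi v}}e^{-(k-\mu)^2/2v}\Big|\le{A\over v}.
\end{equation}
Moreover, for $y>0$ and $k\ge1$,
\begin{gather}
{\rm Pr}(|N(J)-\mu|\ge y)\le2\exp\Big(-{y^2\over2v+2y/3}\Big),\label{4.3}\\
E_\beta(k;J)^2\ge\Big(1+{1\over k}\Big)E_\beta(k-1;J)E_\beta(k+1;J).\label{4.4}
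\end{gather}
\end{cor}

\noindent
Proof. \quad By Lemma \ref{l4} it is enough to treat a finite product (\ref{1.5}). Then (\ref{4.3}) is Bernstein's inequality, and (\ref{4.4}) follows from Newton's inequalities.

For (\ref{4.2}) we may assume $v\ge1$. Put $\varphi(t)=\Xi_\beta(e^{it};J)$. Since $|1-p+pe^{it}|^2=1-2p(1-p)(1-\cos t)$, we have
$$
|\varphi(t)|\le e^{-2vt^2/\pi^2}\qquad(|t|\le\pi).
$$
For $|t|\le1$ the third derivative of $\log(1-p+pe^{it})$ is $O(p(1-p))$, uniformly in $p$. Hence $\log\varphi(t)=i\mu t-vt^2/2+O(v|t|^3)$, and so
$$
|\varphi(t)-e^{i\mu t-vt^2/2}|=O\big(v|t|^3e^{-2vt^2/\pi^2}\big)\qquad(|t|\le1).
$$
The integral of the right hand side is $O(1/v)$. The range $|t|>1$ contributes an exponentially small amount to the Fourier inversion formulas for $E_\beta(k;J)$ and for the Gaussian density. This gives (\ref{4.2}). \hfill$\square$

\medskip
Write $N_\beta(s)$ for the number of points of the unit density Sine$_\beta$ process in $(0,s)$, and $E_\beta(k;s)$ for its distribution. It is proved in \cite{KVV12} that $(N_\beta(s)-s)/\sqrt{\log s}$ converges, as $s\to\infty$, to a centred Gaussian of variance $2/(\beta\pi^2)$.

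\begin{cor}\label{c2}
For every $\beta>0$, as $s\to\infty$, the variance $v(s)$ of $N_\beta(s)$ satisfies $v(s)\sim(2/\beta\pi^2)\log s$, and uniformly in $k$
\begin{equation}\label{4.5}
E_\beta(k;s)={1\over\sqrt{2\pi v(s)}}e^{-(k-s)^2/2v(s)}+O\Big({1\over\log s}\Big).
\end{equation}
\end{cor}

\noindent
Proof. \quad If $v(s)$ were bounded along a sequence $s\to\infty$, the limit in \cite{KVV12} would be degenerate. So $v(s)\to\infty$, and by (\ref{4.2}) the variable $(N_\beta(s)-s)/\sqrt{v(s)}$ is asymptotically a standard Gaussian. Comparing the two limits gives the asymptotic form of $v(s)$. Then (\ref{4.5}) is (\ref{4.2}). \hfill$\square$

\section{Monotonicity in $\beta$}
\setcounter{equation}{0}
One expects the spectrum to become more rigid as $\beta$ increases. Corollary \ref{c2} confirms this for long intervals. We now prove it for intervals of every length, using Lemma \ref{l3}. The method is to propagate convexity backwards along the chain, as in comparison theorems for one-dimensional martingales \cite{Ho98}.

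\begin{lemma}\label{l5}
Let $F$ be a convex function on $\rr$. Then $M_\nu F$ is convex, and $M_\nu F\ge M_{\nu'}F$ whenever $0<\nu\le\nu'$.
\end{lemma}

\noindent
Proof. \quad The function $h_\omega$ in (\ref{3.6}) is bounded and harmonic on the disc, and $h_\omega(0)=0$. The law of $\gamma$ is rotation invariant, so $\E h_\omega(\gamma)=0$. Thus $M_\nu$ fixes the functions $1$ and $\omega$. Taking these two functions and $F$ in (\ref{2.2}) gives, for $x_1<x_2<x_3$,
$$
\det\big[1,\ x_i,\ M_\nu F(x_i)\big]_{i=1,2,3}
=\int_{W_3}\det[M_\nu(x_i,dy_j)]\,\det\big[1,\ y_i,\ F(y_i)\big]_{i=1,2,3}.
$$
The last determinant is nonnegative because $F$ is convex. By Lemma \ref{l3} the integral is nonnegative, which says that $M_\nu F$ is convex.

Next, $\gamma\mapsto F(\omega+h_\omega(\gamma))$ is a convex function of a harmonic function, and so is subharmonic. Its average over the circle $|\gamma|=r$ therefore increases with $r$. Since ${\rm Pr}(|\gamma|^2>u)=(1-u)^\nu$, the radius $|\gamma|$ is stochastically decreasing in $\nu$. This proves the inequality. \hfill$\square$

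\begin{thm}\label{t5}
Let $f$ be a convex function on $\zz$ of at most polynomial growth. For the circular ensemble with $n$ and the arc $J$ fixed, $\E f(N(J))$ is a nonincreasing function of $\beta$. The same is true of $\E f(N_\beta(s))$ for every $s>0$.
\end{thm}

\noindent
Proof. \quad Let $F$ be the piecewise linear interpolation of $f$. It is convex, and $\E f(\lfloor\omega+U\rfloor)=F(\omega)$. With $SF(\omega)=F(\omega+\ell)$, equation (\ref{3.8}) gives
$$
\E f(N(J))=\big(M_{\nu_0}S\,M_{\nu_1}S\cdots M_{\nu_{n-2}}S\,F\big)(\ell).
$$
Each operator here preserves pointwise inequalities, and by Lemma \ref{l5} it preserves convexity. By (\ref{3.7}), increasing $\beta$ increases every $\nu_k$. Changing the $\nu_k$ one at a time and applying Lemma \ref{l5} proves the first assertion. For the second take $\ell=s/n$ and let $n\to\infty$. The expectations converge because all moments do, by Lemma \ref{l4}. \hfill$\square$

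\medskip
The mean of the count does not depend on $\beta$. Choosing $f(k)=k^2$ and $f(k)=\max(1-k,0)$ therefore gives the following.

\begin{cor}\label{c3}
For every $s>0$, the number variance and the gap probability $E_\beta(0;s)$ of the Sine$_\beta$ process are nonincreasing in $\beta$. The same holds for every arc in the circular ensemble.
\end{cor}

In particular, the exact formulas at $\beta=1,2,4$ give bounds on both quantities at all other values of $\beta$, and these bounds are two-sided for $1\le\beta\le4$.

\section*{Appendix A}
\subsection*{Log-concavity for a general weight}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
For a general weight there is no recurrence with independent coefficients. The nonnegativity of the minors of order two can nevertheless be proved directly. We use the four functions theorem in the form given by Karlin and Rinott \cite[Theorem 2.1]{KR80}: if nonnegative measurable functions on $\rr^m$ satisfy
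$$
f_1(X)f_2(Y)\le f_3(X\wedge Y)f_4(X\vee Y)\qquad{\rm for\ all}\ X,Y,
$$
then $\int f_1\int f_2\le\int f_3\int f_4$. Here $\wedge$ and $\vee$ are the coordinatewise minimum and maximum. We first shift the labels of one configuration by one, a device similar to the height shifts used for random surfaces \cite{Sh05}.

\begin{thm}\label{t6}
Let $\beta>0$, let $g\ge0$ be any weight for which (\ref{1.1}) is a PDF, and let $J$ be any interval. Then
\begin{equation}\label{A.1}
E_\beta(k;J)^2\ge E_\beta(k-1;J)E_\beta(k+1;J)\qquad(1\le k\le n-1).
\end{equation}
\end{thm}

\noindent
Proof. \quad The change of variables $x\mapsto1/(t-x)$ preserves the form (\ref{1.1}), with a new weight, and maps a bounded interval $(s,t)$ to a half line. After a reflection if necessary, we may thus assume $J=(s,\infty)$.

Let $P_k(x)$ equal (\ref{1.1}) if $x_1>\dots>x_n$ and exactly $k$ of the $x_i$ exceed $s$, and let it be zero otherwise. Then $E_\beta(k;J)=n!\int P_k$. We claim that for $p,q\in\rr$ and $X,Y\in\rr^{n-1}$,
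\begin{equation}\label{A.2}
P_{k+1}(p,X)\,P_{k-1}(Y,q)\le P_k(p,X\wedge Y)\,P_k(X\vee Y,q).
\end{equation}
Suppose the left hand side is nonzero. Then $p>s\ge q$, the sequence $X$ has $k$ entries exceeding $s$, and $Y$ has $k-1$. Put $V=X\wedge Y$ and $Z=X\vee Y$. The sequences $(p,V)$ and $(Z,q)$ are strictly decreasing, and each has exactly $k$ entries exceeding $s$. The product of the weights $g$ is the same on both sides of (\ref{A.2}).

For the differences involving $p$ or $q$ we have
$$
(p-X_i)(Y_i-q)\le(p-V_i)(Z_i-q).
$$
For the others, with $i<j$,
$$
(V_i-V_j)(Z_i-Z_j)-(X_i-X_j)(Y_i-Y_j)=\max\{0,\,(X_i-Y_i)(Y_j-X_j)\}\ge0 .
$$
Raising these inequalities to the power $\beta$ and multiplying proves (\ref{A.2}). Now apply the four functions theorem in $X$ and $Y$ for fixed $p$ and $q$, and then integrate over $p$ and $q$. \hfill$\square$

\medskip
If $J$ and its complement both have positive $g$-mass, then $E_\beta(k;J)>0$ for $0\le k\le n$. Bender \cite{Be73} showed that for such log-concave distributions, a central limit theorem with diverging scale implies the local one. We obtain the following.

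\begin{cor}\label{c4}
Consider any sequence of ensembles (\ref{1.1}) and intervals $J_n$. Suppose that $(N(J_n)-\mu_n)/\sqrt{v_n}$ converges to a standard Gaussian, for some numbers $\mu_n$ and $v_n\to\infty$. Then
$$
\sup_k\Big|\sqrt{2\pi v_n}\,E_\beta(k;J_n)-e^{-(k-\mu_n)^2/2v_n}\Big|\to0 .
$$
\end{cor}

\noindent
This applies in particular to the counting function at a bulk point for the one-cut potentials of \cite{BMP22}. In contrast to (\ref{4.2}), it gives no rate of convergence.

\end{document}
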